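\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{THEOREM}[section]
\newtheorem{lm}[thm]{LEMMA}
\newtheorem{cl}[thm]{COROLLARY}
\newtheorem{prop}[thm]{PROPOSITION}
\theoremstyle{definition}
\newtheorem{defi}[thm]{DEFINITION}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathcal P}
\newcommand{\EE}{\mathcal E}
\newcommand{\MM}{\mathcal M}
\newcommand{\GG}{\mathcal G}
\newcommand{\DD}{\mathcal D}
\newcommand{\NN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\ddt}{\frac{\rm d}{{\rm d}t}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\pfof}[1]{\noindent{\bf Proof of #1:} }
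\newcommand{\eop}{\hfill$\blacksquare$\medskip}

\begin{document}
\title{\sc Global solutions and partial regularity beyond blow-up\\
for the three dimensional Patlak-Keller-Segel model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In three dimensions, solutions of the parabolic-elliptic Patlak-Keller-Segel
equation can blow up whatever their mass. We show that every integrable
initial density, with no assumption on its size, symmetry, moments or entropy,
gives rise to a global renormalized solution which is regular outside a closed
set of zero three dimensional parabolic Hausdorff measure. This solution agrees
with the classical one up to the first singularity. It discards the mass that
collapses, has no singularities after a time proportional to the square of the
initial mass, and is asymptotically Gaussian. The proof rests on a controlled
concentration inequality that bounds the Newtonian energy by the mass alone, on
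a local regularity theorem for subsolutions, and on an interaction estimate
showing that mass can move infinitely fast only along lines. We do not prove
uniqueness after the first singularity.
\end{abstract}

\centerline{Mathematics subject classification numbers: 35K55, 35B44, 35B65, 92C17}

\section{Introduction}

\subsection{The PKS system in three dimensions}

The Patlak-Keller-Segel (PKS) system \cite{Pa,KS} describes diffusing cells
that climb the gradient of a chemical of their own making. It also describes a
cloud of self-gravitating Brownian particles. In $\R^3$ it reads
\begin{equation}\label{pks}
\partial_t\rho=\Delta\rho-\dv(\rho\nabla c)\,,\qquad c=G*\rho\,,\qquad
G(x)=\frac1{4\pi|x|}\,,\qquad \rho(0)=\rho_0\,.
\end{equation}
A \emph{density} is a non-negative integrable function, and its \emph{mass} is
its integral. We write $M$ for the mass of $\rho_0$.

In the plane, the contest between diffusion and attraction is decided by the
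mass. Below $8\pi$ solutions spread \cite{BDP}. At $8\pi$, Blanchet, Carlen and
Carrillo \cite{BCC} found basins of attraction for the steady states, using a
second Lyapunov functional and a method they called controlled concentration;
the case of finite second moment was recently settled by Buseghin and Collot
\cite{BC}. Above $8\pi$ solutions blow up, and continuations past the blow-up
time were described by Vel\'azquez \cite{Ve} and constructed in \cite{DS,LSV}.
These continuations rely on two planar facts. The mass is scale invariant, so
that small local mass implies regularity \cite{LSV,CLW}. And the kernel in the
symmetrized weak form of the equation is bounded, so that the mass controls the
nonlinearity.

Both facts fail in $\R^3$. The scaling
\begin{equation}\label{scal}
\rho^r(t,x)=r^2\rho(r^2t,rx)\,,\qquad c^r(t,x)=c(r^2t,rx)
\end{equation}
divides the mass by $r$, and the kernel is as singular as $G$. The virial
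identity $\ddt\int|x|^2\rho=6M-\int\rho\,c$ and Jensen's inequality show that
blow-up occurs as soon as
\begin{equation}\label{crit}
M^3>1152\,\pi^2\int_{\R^3}|x|^2\rho_0\dd x\,,
\end{equation}
which is possible for every $M>0$; see \cite{Bi,CPZ}. Several mechanisms are
known: self-similar collapse at a point \cite{BCKSV}, imploding spherical
shells \cite{CGMN}, and concentration on a circle, with the planar steady state
as cross section \cite{HNS}.

Much less is known about what happens next. For radial data the system reduces
to a scalar equation with a comparison principle, and Fl\"uchter \cite{Fl} used
this to construct measure valued continuations. Without symmetry, the closest
results known to us concern the parabolic-parabolic system: Zhigun \cite{Zh}
constructed global generalized supersolutions, and Winkler \cite{Wi2}
constructed generalized solutions in the presence of a superlinear degradation
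term. These results do not estimate the set of singularities.

\emph{Our aim is to give \eqref{pks} a global theory of the kind that Leray
\cite{Le} and Caffarelli, Kohn and Nirenberg \cite{CKN} gave to the
Navier-Stokes equations}: a solution for all data and all times, which is
regular outside a small closed set. Under \eqref{crit}, the virial identity
rules out a global weak solution that is a density of constant mass with
locally integrable energy $\int\rho\,c$. One must either admit singular measures
or let the collapsed mass leave the system. We follow the second course. The
situation is then like that of the harmonic map flow \cite{CS}, whose weak
solutions discard the energy that concentrates.

\subsection{The stress and a second functional}

Let $v$ be a bounded density and $w=G*v$. The \emph{stress} $\Sigma=\Sigma[v]$,
which goes back to Irving and Kirkwood \cite{IK}, is obtained by spreading the
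interaction of each pair of points along the segment joining them:
\begin{equation}\label{stress}
\int\Sigma:\Xi\dd x=\frac1{8\pi}\iint\frac{v(x)v(y)}{|x-y|}
\int_0^1\Xi\big(y+s(x-y)\big)\omega\cdot\omega\dd s\dd x\dd y\,,
\qquad \omega=\frac{x-y}{|x-y|}\,,
\end{equation}
for bounded matrix fields $\Xi$. It is an integrable field of non-negative
symmetric matrices. Symmetrizing in $x$ and $y$ gives, for smooth $\psi$ with
bounded first and second derivatives,
\begin{equation}\label{stress2}
\int v\,\nabla w\cdot\nabla\psi=-\int\Sigma:D^2\psi\,,\qquad
\int\tr\Sigma=\frac12\int vw=\frac12\int|\nabla w|^2\,.
\end{equation}
Thus \eqref{pks} says that $\partial_t\rho=\Delta\rho-\dv\dv\Sigma[\rho]$.

The free energy is unbounded below in $\R^3$, and we make no use of it. Its
place is taken by the functional $\int(\rho-\log(1+\rho))$, which is bounded by
the mass. Formally,
\[
\ddt\int\big(\rho-\log(1+\rho)\big)\le-\int|\nabla\log(1+\rho)|^2
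+\int\nabla\log(1+\rho)\cdot\nabla c\,,
\]
and the last integral equals $\int\rho\log(1+\rho)$. So, after integration in
time, the energy $\int|\nabla c|^2$ controls the entropy
$\int\rho\log(1+\rho)$. Estimates on $\nabla\log(1+\rho)$ of this type are
familiar from Winkler's work \cite{Wi1}. Our main observation is that the
entropy in turn controls the energy, \emph{with an arbitrarily small constant},
up to terms that involve only the mass. The two inequalities together bound
both quantities.

\subsection{The main results on the PKS equation}

Let $I_r=(-r^2,r^2)$, $Q_r=I_r\times B_r$ and $Q_r(z)=z+Q_r$. These cylinders
are the balls of the parabolic metric $\max\{|t|^{1/2},|x|\}$, in which
space-time has dimension five. The three dimensional parabolic Hausdorff measure
is
\[
\PP^3(E)=\lim_{\delta\to0}\,\inf\Big\{\sum_jr_j^3\ :\ E\subset\bigcup_jQ_{r_j}(z_j)\,,\ r_j<\delta\Big\}\,.
\]
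We write $\Gamma_t$ for the heat kernel, and $C$ for absolute constants;
subscripts indicate dependence on parameters. The following definition is in
the spirit of DiPerna and Lions \cite{DL}.

\begin{defi}[Dissipative renormalized solutions]\label{def}
A measurable curve of densities $(\rho(t))_{t\ge0}$, with $c=G*\rho$, is a
\emph{dissipative renormalized solution} of \eqref{pks} if:
\begin{itemize}
\item[(1.1.1)] $\int\rho(t)\le M$ for all $t$, and $\rho(t)\to\rho_0$ in $L^1$
as $t\to0$.
\item[(1.1.2)] $\nabla c$ and $\nabla\log(1+\rho)$ belong to
$L^2((0,T)\times\R^3)$ for every $T$.
\item[(1.1.3)] For every $\beta\in C^2([0,\infty))$ such that $\beta'$ has
compact support,
\begin{equation}\label{ren}
\partial_t\beta(\rho)=\Delta\beta(\rho)-\beta''(\rho)|\nabla\rho|^2
-\nabla\beta(\rho)\cdot\nabla c+\beta'(\rho)\rho^2
\end{equation}
in the sense of distributions on $(0,\infty)\times\R^3$.
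\end{itemize}
\end{defi}

Note that \eqref{ren} is an equality, with no defect measure. Such a solution
satisfies \eqref{pks} in the usual weak sense wherever it is locally bounded.
Mass can be lost only through infinite values of the density.

\begin{thm}[Existence and partial regularity]\label{main}
Let $\rho_0$ be any density on $\R^3$, of mass $M>0$. There are a dissipative
renormalized solution $\rho$ and a relatively closed set
$S\subset(0,\infty)\times\R^3$ such that:
\begin{itemize}
\item[\rm(1.2.1)] $\PP^3(S)=0$. In particular, for almost every $t$ the slice
$S_t\subset\R^3$ has zero length.
\item[\rm(1.2.2)] Outside $S$, $\rho$ and all its spatial derivatives are
locally Lipschitz in $(t,x)$, and \eqref{pks} holds almost everywhere.
\item[\rm(1.2.3)] For all $T>0$,
\begin{equation}\label{apriori}
\int_0^T\!\!\int_{\R^3}\Big(|\nabla c|^2+|\nabla\log(1+M^2\rho)|^2
+\rho\log(1+M^2\rho)\Big)\dd x\dd t\le C\,(M^3+MT)\,.
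\end{equation}
\item[\rm(1.2.4)] $\int\rho(t)\le\int\rho(s)$ for almost every $s$ and all
$t\ge s$.
\end{itemize}
\end{thm}

\begin{thm}[Large time asymptotics]\label{large}
There is an absolute constant $C_*$ such that, for the solution of
Theorem~{\rm\ref{main}} and all $t\ge C_*M^2$, the slice $S_t$ is empty,
$\|\rho(t)\|_\infty\le CMt^{-3/2}$, and $\int\rho(t)$ is a constant
$M_\infty>0$. Moreover,
\[
\lim_{t\to\infty}\|\rho(t)-M_\infty\Gamma_t\|_1=0\qquad\text{and}\qquad
M_\infty^3\le1152\,\pi^2\int_{\R^3}|x|^2\rho_0\dd x\,.
\]
\end{thm}

So mass is indeed lost under \eqref{crit}, but never all of it. The next result
shows that our solutions are continuations of the classical ones.

\begin{thm}[Weak-strong uniqueness]\label{ws}
Let $\rho_0$ be a bounded density, and let $\bar\rho$ be the classical solution
of \eqref{pks}, with maximal existence time $T^*$. Every dissipative
renormalized solution with data $\rho_0$ equals $\bar\rho$ almost everywhere on
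$(0,T^*)\times\R^3$.
\end{thm}

\subsection{Controlled concentration inequalities}

We construct $\rho$ by adding the damping term $-\rho^3/n$ to \eqref{pks} and
letting $n\to\infty$. Our estimates use nothing about this term except its
sign, so we state them for subsolutions.

\begin{defi}[Subsolutions]
A \emph{subsolution} in a cylinder is a pair $(u,c)$, smooth on its closure,
such that
\[
u\ge0\,,\qquad -\Delta c=u\,,\qquad
k:=\Delta u-\dv(u\nabla c)-\partial_tu\ge0\,.
\]
A \emph{global subsolution} is a smooth curve $(u(t))_{t\ge0}$ of Schwartz
functions that satisfies these conditions with $c=G*u$.
\end{defi}

\begin{thm}[Concentration control for the energy]\label{energy}
Every global subsolution with $\int u(0)\le M$ satisfies \eqref{apriori}, with
$u$ in place of $\rho$.
\end{thm}

\begin{thm}[Local regularity]\label{epsreg}
For each $A\ge1$ there are $\eps_A>0$ and $C_A$ such that every subsolution in
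$Q_r$ with
\[
\frac1{r^3}\int_{Q_r}|\nabla c|^2\le A\qquad\text{and}\qquad
\sup_{t\in I_r}\frac1r\int_{B_r}u(t)\le\eps_A
\]
satisfies $u\le C_Ar^{-2}$ in $Q_{r/4}$.
\end{thm}

Theorem~\ref{epsreg} is not a perturbative statement. An arbitrarily small mass
can be concentrated enough for attraction to dominate, and one has to show that
such a clump cannot survive. The reason is geometric. If the mass is small,
most planes parallel to a given one are \emph{thin}: they have little mass near
them, on every scale. The force across a thin plane is at most a small multiple
of the entropy, and the virial identity can be localized to the slabs between
thin planes. The thin planes move with the solution. We follow them by sliding
parabolas along the potential of a one dimensional marginal, a device borrowed
from the Alexandrov-Bakelman-Pucci method \cite{CC}. The subsequent iteration
over scales follows the pattern of \cite{CKN}.

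These two theorems give a singular set of locally \emph{finite} $\PP^3$
measure. That is not enough for (1.1.3), since such a set could contain a whole
ball at a single instant. What must be excluded is that a vanishing amount of
mass sweeps through a positive volume in a vanishing time. We do this with an
analogue of the interaction Morawetz estimate \cite{CKSTT}. It forces the mass
to lie on a line during such an event, and a line moving in a Lipschitz way
sweeps no volume.

\subsection{Further developments}

Several questions remain open. We do not know whether the continuation is
unique, or whether the exponent $3$ in (1.2.1) is optimal. In view of the ring
singularities of \cite{HNS}, one should not expect \emph{every} slice $S_t$ to
have zero length. We do not treat continuations in which the collapsed mass
goes on attracting, as it does in \cite{DS,Fl}. Finally, the use of planes is
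particular to dimension three, where the critical mass of a ball is
proportional to its radius.

\subsection{A brief outline of the rest of the paper}

Section 2 develops the thin plane method and proves the global estimates.
Section 3 localizes the method and proves Theorem~\ref{epsreg}. Section 4
contains the rigidity result for fast motions. In Section 5 we pass to the limit
and prove Theorems~\ref{main}, \ref{large} and \ref{ws}.

\section{The stress across thin planes}

\subsection{Basic identities}

For a subsolution and a test function $\psi(x)$ with compact support,
integration by parts using $u=-\Delta c$ gives
\begin{equation}\label{maxwell}
\int u\,\nabla c\cdot\nabla\psi=\int\Big(D^2\psi\,\nabla c\cdot\nabla c
-\tfrac12|\nabla c|^2\Delta\psi\Big)\,.
\end{equation}
A global subsolution satisfies, with $\Sigma=\Sigma[u]$,
\begin{equation}\label{glob}
\partial_tu=\Delta u-\dv\dv\Sigma-k\,,\qquad
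\int u(T)+\int_0^T\!\!\int k=\int u(0)\,.
\end{equation}
Throughout we put
\[
L=\log(1+u)\,,\qquad \Phi=u-L\,,\qquad \DD=|\nabla L|^2+\frac{u(u+k)}{1+u}\,,
\]
and we use the elementary inequalities $L^2\le u$ and
$0\le\Phi\le\min\{u,\frac12L^2e^L\}$.

\begin{lm}[Equation for $\Phi$]\label{phi}
Let $(u,c)$ be a subsolution, $b=b(t)\in\R^3$, and $\tilde c=c-b\cdot x$. Then
\begin{equation}\label{phieq}
\partial_t\Phi=\Delta\Phi-\dv(u\nabla\tilde c+\Phi b)+f\,,\qquad
f=\nabla L\cdot\nabla\tilde c-\DD\,.
\end{equation}
Moreover $f\le\frac12|\nabla\tilde c|^2-\frac12\DD$ and
$|f|\le|\nabla\tilde c|^2+2\DD$.
\end{lm}

\pf Since $\partial_tu=\Delta u-\nabla u\cdot\nabla c+u^2-k$, we have
\[
\partial_tL=\Delta L+|\nabla L|^2-\nabla L\cdot\nabla c+\frac{u^2-k}{1+u}\,.
\]
Subtract this from the equation for $u$. The bounds on $f$ follow from Young's
inequality. \eop

\subsection{Sliding parabolas}

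Let $K,\ell>0$ and $\T=\R/\ell\Z$. We identify functions on $\T$ with periodic
functions on $\R$.

\begin{lm}[One dimensional virial inequality]\label{oned}
Let $I$ be a compact interval, and let $\mu\ge0$ be $C^1$ on $I\times\T$, with
$\int_\T\mu(t)\le K\ell$ for all $t$. Let $\nu,g_1,g_0\in L^1(I\times\T)$ with
$\nu\ge0$, and suppose that for almost every $t$,
\[
\partial_t\mu=\partial_a^2(\mu-\nu)+\partial_ag_1+g_0
\]
in the sense of distributions on $\T$. Let $\GG_t$ be the set of $a\in\T$ such
that $\int_{a-s}^{a+s}\mu(t)\le8Ks$ for all $s>0$. Then
\[
\int_I\!\int_\T\nu\le2\int_I\!\int_{\GG_t}\nu+\int_I\!\int_\T\mu
+\ell\|g_1\|_1+\ell^2\|g_0\|_1+K\ell^3\,.
\]
\end{lm}

\pf Let $N(a)=a(\ell-a)/(2\ell)-\ell/12$ on $[0,\ell]$. On $\T$ we have
$N''=\delta_0-1/\ell$, $|N|\le\ell/12$ and $|N'|\le1/2$. Let $P=N*\mu$, and let
bars denote averages over $\T$. Then $P''=\mu-\bar\mu$, with $\bar\mu\le K$, and
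$|P|\le K\ell^2/12$. Almost everywhere,
\begin{equation}\label{Pt}
\partial_tP=\mu-\bar\mu-\nu+\bar\nu+R\,,\qquad R=N'*g_1+N*g_0\,.
\end{equation}
Define
\[
U(t,y)=\max_{a\in\R}\Big[P(t,a)-\frac K2(a-y)^2\Big]\,.
\]
This function is Lipschitz, periodic in $y$, and bounded by $K\ell^2/12$ in
absolute value. Let $\mathcal C_t$ be the closed set of points $a$ that are
maximizers for some $y$. If $a\in\mathcal C_t$, then for all $s>0$,
\[
\int_{-s}^s(s-|\sigma|)\big(\mu(a+\sigma)-\bar\mu\big)\dd\sigma
=P(a+s)+P(a-s)-2P(a)\le Ks^2\,.
\]
Hence $\int(s-|\sigma|)_+\,\mu(a+\sigma)\dd\sigma\le2Ks^2$. Using this with $2s$
in place of $s$, we see that $\mathcal C_t\subset\GG_t$.

If $a$ is a maximizer for $y$, then $y=\Theta(a):=a-P'(a)/K$. The map $\Theta$
induces a $C^1$ map of $\T$. On $\mathcal C_t$ we have
$-K\le P''\le K$, so that $0\le\Theta'\le2$ there. Since $\Theta$ sends null sets
to null sets, for almost every $(t,y)$ the identity \eqref{Pt} holds at every
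maximizer $a$, and $U$ is differentiable in $t$. At such a point
$\partial_tU(t,y)=\partial_tP(t,a)$, and therefore
\[
\bar\nu(t)\le\partial_tU(t,y)+\nu(t,a)+\bar\mu(t)+\|R(t)\|_\infty\,.
\]
Integrate over $y\in\T$. By the area formula, the second term on the right
contributes at most $\int_{\mathcal C_t}\nu\,\Theta'\le2\int_{\GG_t}\nu$. Now
integrate over $I$. \eop

We shall apply this with $\mu$ the \emph{periodic marginal} of a density
$\varrho$, that is, the push-forward of $\varrho$ under $x\mapsto x_3$ modulo
$\ell$. Call the plane $\{x_3=a\}$ \emph{thin} for $\varrho$ if
$\int_{|x_3-a|<s}\varrho\le8Ks$ for all $s>0$. Every point of $\GG_t$ gives thin
planes. Let $\NN(x)$ be the set of $y$ such that the segment $[x,y]$ meets a
thin plane. Note that $y\in\NN(x)$ if and only if $x\in\NN(y)$.

\begin{lm}[Interaction across thin planes]\label{thin}
If $\int\varrho\le K\ell$, then for all $x\in\R^3$ and $\lambda\ge0$,
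\[
\int_{\NN(x)\cap\{\varrho\le\lambda\}}\frac{\varrho(y)}{|x-y|}\dd y
\le CK\log\Big(2+\frac{\ell^2\lambda}K\Big)\,.
\]
\end{lm}

\pf Let $s_0=\ell(1+\ell^2\lambda/K)^{-1/2}$. The region $|x-y|\le s_0$
contributes at most $2\pi\lambda s_0^2\le2\pi K$, and the region $|x-y|>\ell$ at
most $K$. The rest is covered by at most $1+\log_2(\ell/s_0)$ shells
$s/2<|x-y|\le s$. If such a shell meets $\NN(x)$, it lies within distance $2s$
of a thin plane. Its mass is then at most $16Ks$, and it contributes at most
$32K$. \eop

\subsection{The global estimates}

\pfof{Theorem~\ref{energy}} By \eqref{scal} we may take $M=1$. Let
$Y=\int_0^T\!\int|\nabla c|^2$, which is finite. Integrating \eqref{phieq} with
$b=0$, we find
\begin{equation}\label{entr}
\int_0^T\!\!\int|\nabla L|^2\le2+Y\,,\qquad
\int_0^T\!\!\int uL=\int_0^T\!\!\int\nabla L\cdot\nabla c\le1+Y\,.
\end{equation}
Let $K\le1$ and $\ell=1/K$. By \eqref{glob}, Lemma~\ref{oned} applies to the
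periodic marginals $\mu$, $\nu$, $g_0$ of $u$, $\Sigma_{33}$, $-k$, with $g_1=0$
and $\|g_0\|_1\le1$. In \eqref{stress}, only pairs with $y\in\NN(x)$ contribute
to $\int_{\GG_t}\nu$. At the cost of a factor $2$ we may assume that
$u(y)\le u(x)$. By Lemma~\ref{thin},
\[
\int_{\GG_t}\nu\le CK\int u\log(2+K^{-3}u)\le CK\int uL+C\,.
\]
The same holds in the other two coordinate directions. Adding the three
inequalities given by Lemma~\ref{oned}, and using \eqref{stress2} and
\eqref{entr}, we get
\[
Y\le CK(1+Y)+CT+CK^{-2}\,.
\]
Choose $K$ to be a small absolute constant. Then $Y\le C(1+T)$, and \eqref{entr}
gives the rest. \eop

The second global estimate says that on most scales the stress points towards
the nearby mass. Let $\Pi(y)=|y|^2\,{\rm Id}-y\otimes y$, which is a
non-negative matrix, and define
\[
\MM_r[u](t,x)=\frac1{r^3}\,\Sigma(t,x):\int_{|x-y|<4r}\Pi(x-y)\,u(t,y)\dd y\ \ge0\,.
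\]
Under \eqref{scal} both $\Sigma$ and $\MM$ scale like $u$; in particular
$\int_{Q_2}\MM_1[u^r]=r^{-3}\int_{Q_{2r}}\MM_r[u]$.

\begin{lm}[Alignment of the stress]\label{mora}
If $u$ is a global subsolution with $\int u(0)\le1$, then
\[
\sum_{j\ge2}\int_0^T\!\!\int\MM_{2^{-j}}[u]\le C(1+T)\,.
\]
\end{lm}

\pf Let $W\ge0$ be smooth away from the origin, even, equal to $|x|$ on $B_1$,
and constant outside $B_2$. Then $\Delta W\le C/|x|$ and
$D^2W\ge1_{B_1}|x|^{-3}\Pi(x)-C\,{\rm Id}$. By \eqref{glob},
\[
\ddt\,\frac12\int u\,(W*u)\le\int u\,(\Delta W*u)-\int\Sigma:(D^2W*u)\,.
\]
Since $W$ is bounded, Theorem~\ref{energy} and \eqref{stress2} give
\[
\int_0^T\!\!\int\Sigma(t,x):\int_{|x-y|<1}\frac{\Pi(x-y)}{|x-y|^3}\,u(t,y)\dd y\dd x\dd t
\le C(1+T)\,.
\]
Finally, the sum of $r^{-3}$ over dyadic $r>|x-y|/4$ is at most $C|x-y|^{-3}$.
\eop

\section{Proof of the local regularity theorem}

For a subsolution in $Q_r$, let $b_r(t)$ be the average of $\nabla c(t)$ over
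$B_r$, and define the scale invariant quantities
\[
m(r)=\sup_{t\in I_r}\frac1r\int_{B_r}u\,,\qquad
E(r)=\frac1{r^3}\int_{Q_r}|\nabla c-b_r|^2\,,\qquad
d(r)=\|b_r\|_{L^2(I_r)}\,,
\]
and $X(r)=m(r)+E(r)$. When $r=1$ we omit it from the notation, and we put
\[
\tilde c=c-b\cdot x\,,\qquad v=u1_{B_{3/4}}\,,\qquad w=G*v\,,\qquad
h=\tilde c-w\,,\qquad\Sigma=\Sigma[v]\,.
\]
If $\zeta\in C_c^\infty(B_1)$ is non-negative and equals $1$ on $B_{3/4}$, then
by Sobolev's inequality,
\[
\|\nabla w\|_2^2=\int vw\le\int u\zeta w=\int\nabla\tilde c\cdot\nabla(\zeta w)
\le C\|\nabla\tilde c\|_{L^2(B_1)}\|\nabla w\|_2\,.
\]
Since $h$ is harmonic in $B_{3/4}$, it follows that
\begin{equation}\label{wh}
\int_{I_1}\!\int\tr\Sigma+\int_{I_1}\|\nabla h\|_{C^1(B_{5/8})}^2\le CE\,.
\end{equation}

\subsection{Small mass carries little stress}

\begin{prop}[Local concentration control]\label{local}
Let $(u,c)$ be a subsolution in $Q_1$ with $m\le1/2$ and $d\le D$, where
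$D\ge1$. Let $\delta=1/\log(1/m)$. Then
\[
\int_{I_1}\!\int_{B_{1/2}}\tr\Sigma+\int_{I_1}\!\int_{B_{1/4}}|\nabla w|^2
\le C_D\,\delta X\,.
\]
\end{prop}

\pf If $m=0$, then $\delta=0$ and both sides vanish. So let $m>0$.

\smallskip
\emph{Step 1: The entropy.} Test \eqref{phieq} against a non-negative cut-off
supported in $B_1$ and equal to $1$ on $B_{7/8}$. Using $\Phi\le u$,
\eqref{maxwell} for $\tilde c$, and the bounds on $f$ in Lemma~\ref{phi}, we get
\begin{equation}\label{s1}
\int_{I_1}\!\int_{B_{7/8}}\big(\DD+|f|\big)\le C_DX\,.
\end{equation}
Next, $\int u\zeta L=\int\nabla\tilde c\cdot\nabla(\zeta L)$ for
$\zeta\in C_c^\infty(B_{7/8})$. Since $L^2\le u$, this yields
\begin{equation}\label{s2}
\int_{I_1}\!\int_{B_{3/4}}uL\le C_DX\,.
\end{equation}

\emph{Step 2: $\Phi$ is negligible.} On $B_{3/4}$ we have
$\|L\|_2^2\le C\|L\|_1^{4/5}\|L\|_{H^1}^{6/5}$. By \eqref{s1}, H\"older's
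inequality and $m\le X$,
\[
\int_{I_1}\!\int_{B_{3/4}}L^2\le C_D\,m^{4/5}X^{3/5}\le C_D\,m^{2/5}X\,.
\]
Where $L\le1/(5\delta)$ we have $\Phi\le\frac12m^{-1/5}L^2$, and elsewhere
$\Phi\le5\delta\,uL$. With \eqref{s2}, this gives
\begin{equation}\label{s3}
\int_{I_1}\!\int_{B_{3/4}}\Phi\le C_D\,\delta X\,.
\end{equation}

\emph{Step 3: The virial inequality.} In $B_{3/4}$, equation \eqref{phieq} reads
\[
\partial_t\Phi=\Delta\Phi-\dv\dv\Sigma-\dv(u\nabla h+\Phi b)+f\,.
\]
Fix $\chi\in C_c^\infty(B_{5/8})$ with $0\le\chi\le1$ and $\chi=1$ on $B_{1/2}$.
Take $K=\ell=\sqrt m$, and let $\mu$ and $\nu$ be the periodic marginals of
$\varrho:=\chi\Phi$ and $\chi\Sigma_{33}$. Test the equation against
$\chi(x)\phi(x_3)$ with $\phi$ periodic. The terms containing $\phi''$ are
$\int_\T(\mu-\nu)\phi''$. The terms containing $\phi'$ and $\phi$ define $g_1$
and $g_0$, and by \eqref{wh} and \eqref{s1},
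\[
\|g_1\|_1+\|g_0\|_1\le C_D\big(X+m\sqrt E\big)\le C_DX\,.
\]
Since $\int_\T\mu\le m=K\ell$, Lemma~\ref{oned} and \eqref{s3} give
\begin{equation}\label{s4}
\int_{I_1}\!\int\chi\Sigma_{33}\le2\int_{I_1}\!\int_{\GG_t}\nu+C_D(\delta+\sqrt m)X\,.
\end{equation}
On the segment $[x,y]$ we have $\chi\le\chi(y)+C|x-y|$. Hence, by
\eqref{stress} and symmetry,
\[
\int_{\GG_t}\nu\le C\int v(x)\int_{\NN(x)\cap\{v\le v(x)\}}
\Big(\frac{\chi(y)v(y)}{|x-y|}+v(y)\Big)\dd y\dd x\,,
\]
where $\NN$ refers to the planes that are thin for $\varrho$. Write
$\chi v=\varrho+\chi L$. Since $\varrho\le v$, Lemma~\ref{thin} bounds the
contribution of $\varrho$ to the inner integral by
$C\sqrt m\log(2+v(x))$. The contribution of $\chi L$ is at most
$C\|L\|_{L^2(B_1)}\le C\sqrt m$, and the last term gives at most $m$. By
\eqref{s2},
\[
\int_{I_1}\!\int_{\GG_t}\nu\le C\sqrt m\int_{I_1}\!\int_{B_{3/4}}u(1+L)
\le C_D\sqrt m\,X\,.
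\]
Insert this in \eqref{s4}, note that $\sqrt m\le C\delta$, and add over the
three directions. This proves the bound on $\tr\Sigma$.

\smallskip
\emph{Step 4: The field.} Let $\zeta\in C_c^\infty(B_{1/2})$ with
$0\le\zeta\le1$ and $\zeta=1$ on $B_{1/4}$. Then
\[
\int\zeta|\nabla w|^2=\int\zeta vw+\frac12\int w^2\Delta\zeta
\le2\int\zeta\tr\Sigma+Cm^2\,.
\]
Here we used \eqref{stress}, the Lipschitz continuity of $\zeta$, and
$\|w\|_{L^2(B_1)}\le Cm$. Since $m^2\le C\delta X$, the proof is complete. \eop

\subsection{A one-step estimate}

\begin{lm}[Decay of mass and excess]\label{step}
There is an absolute constant $C_0$ with the following property. For each
$D\ge1$ there are $\theta\in(0,1/16]$ and $m_*\in(0,1/2]$ such that every
subsolution in $Q_r$ with $d(r)\le D$ and $m(r)\le m_*$ satisfies
\[
X(\theta r)\le\theta^{3/2}X(r)\qquad\text{and}\qquad
d(\theta r)\le d(r)+C_0\,X(r)^{1/2}\,.
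\]
\end{lm}

\pf Take $r=1$ and any $\theta\le1/16$. Since
$\nabla c=b+\nabla w+\nabla h$, Proposition~\ref{local} and \eqref{wh} give
\begin{equation}\label{Ed}
E(\theta)\le\big(C\theta^2+C_D\theta^{-3}\delta\big)X\,,\qquad
d(\theta)\le d+\big(C+C_D\theta^{-3}\delta\big)^{1/2}X^{1/2}\,.
\end{equation}
For the first bound we compared $\nabla c$ with the constant vector
$b(t)+\nabla h(t,0)$.

To estimate the mass, fix $t_1\in I_\theta$. Put $\tau=(16D)^{-2}$ and
$\xi(t)=\int_{t_1}^tb$, so that $|\xi|\le1/16$ on $[t_1-\tau,t_1]$. With $\zeta$
as in Step 4 above, let
\[
\psi(t,x)=\zeta(x)\,\Gamma_{t_1+\theta^2-t}\big(x-\xi(t)\big)\,.
\]
Every term of $\partial_t\psi+\Delta\psi+b\cdot\nabla\psi$ that does not cancel
contains a derivative of $\zeta$, so this expression is bounded by $C(1+|b|)$.
Also $\psi(t_1-\tau)\le C_D$ and $|\nabla\psi|+|D^2\psi|\le C\theta^{-5}$. Since
$k\ge0$,
\[
\ddt\int u\psi\le\int u\big(\partial_t\psi+\Delta\psi+b\cdot\nabla\psi\big)
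+\int u\,\nabla h\cdot\nabla\psi-\int\Sigma:D^2\psi\,.
\]
Integrating, and using $m\sqrt E\le\sqrt m\,X\le C\delta X$, we obtain
\[
\int u(t_1)\psi(t_1)\le C_D\,m+C_D\,\theta^{-5}\delta X\,.
\]
As $\psi(t_1)\ge C^{-1}\theta^{-3}$ on $B_\theta$, it follows that
$m(\theta)\le C_D(\theta^2+\theta^{-3}\delta)X$. Combine this with \eqref{Ed}.
Choose first $\theta$ and then $m_*$ small, depending on $D$. \eop

\subsection{Iteration}

\pfof{Theorem~\ref{epsreg}} Take $r=1$ and $\eps_A\le1$. Fix $z\in Q_{1/2}$, and
compute $m$, $X$ and $d$ on cylinders centered at $z$. At radius $1/2$ we have
$m\le2\eps_A$, $X\le10A$ and $d\le\sqrt{2A}$. Let
\[
D=\sqrt{2A}+2C_0\sqrt{10A}\,,
\]
and let $\theta$ and $m_*$ be given by Lemma~\ref{step}. Choose $j_0$ with
$10A\,\theta^{3j_0/2}\le m_*$, and set $\eps_A=\theta^{j_0}m_*/2$. With
$r_j=\theta^j/2$, we claim that for all $j\ge0$,
\[
X(r_j)\le10A\,\theta^{3j/2}\,,\qquad
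d(r_j)\le\sqrt{2A}+C_0\sqrt{10A}\sum_{i<j}\theta^{3i/4}\le D\,.
\]
This follows by induction from Lemma~\ref{step}. Its hypothesis
$m(r_j)\le m_*$ holds for $j\le j_0$ because $m(r_j)\le2\eps_A\theta^{-j}$, and
for $j\ge j_0$ because $m(r_j)\le X(r_j)$.

Now redefine $v=u1_{B_{1/2}}$, $w=G*v$ and $h=c-w$. Since $z$ was arbitrary, we
have shown that
\begin{equation}\label{morrey}
\int_{B_s(x)}v(t)\le C_As^{5/2}\qquad\text{for all } t\in I_{1/2},\ x\in\R^3,\ s>0\,.
\end{equation}
Summing over dyadic shells gives $|\nabla w|\le C_A$. Hence
$H(t):=\|\nabla h(t)\|_{C^1(B_{7/16})}$ satisfies
$\|H\|_{L^2(I_{1/2})}\le C_A$.

Fix $(t_1,x_1)\in Q_{1/4}$, and solve $\xi'=\nabla h(t,\xi)$ with
$\xi(t_1)=x_1$. There is $\tau=\tau(A)\le1/8$ such that $|\xi-x_1|\le1/32$ on
$[t_1-\tau,t_1]$. Let $\zeta$ be a cut-off equal to $1$ on $B_{1/16}(x_1)$ and
supported in $B_{1/8}(x_1)$. For small $\sigma>0$, put $s=t_1+\sigma-t$ and
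$\psi=\zeta\,\Gamma_s(x-\xi)$. Then, by \eqref{morrey},
\begin{align*}
\ddt\int u\psi&\le C_A(1+H)+\int v\,\big(|\nabla w|+H|x-\xi|\big)\,|\nabla\Gamma_s(x-\xi)|\\
&\le C_A\big(1+H+s^{-3/4}+Hs^{-1/4}\big)\,.
\end{align*}
The integral of the right side over $[t_1-\tau,t_1]$ is bounded independently of
$\sigma$, and $\psi(t_1-\tau)\le C_A$. Letting $\sigma\to0$ gives
$u(t_1,x_1)\le C_A$. \eop

\begin{cl}[Small energy implies regularity]\label{smallen}
There is $\eps_0>0$ such that every subsolution in $Q_r$ with
$\int_{Q_r}|\nabla c|^2\le\eps_0r^3$ satisfies $u\le Cr^{-2}$ in $Q_{r/8}$.
\end{cl}

\pf Take $r=1$. Since $u=-\Delta c$, we have
$\int_{I_1}\int_{B_{3/4}}u\le C\sqrt{\eps_0}$. So
$\int_{B_{3/4}}u(t_0)\le C\sqrt{\eps_0}$ for some $t_0\in(-1,-1/4)$. Test the
equation against a cut-off from time $t_0$ onwards, and use \eqref{maxwell}.
This gives $m(1/2)\le C(\sqrt{\eps_0}+\eps_0)$. For small $\eps_0$,
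Theorem~\ref{epsreg} applies in $Q_{1/2}$ with $A=1$. \eop

\section{Rigidity of fast motions}

Theorem~\ref{epsreg} needs the mass to be small at \emph{all} times in $I_r$,
whereas at a typical singular point we shall know only that it is small on
average. The next result closes this gap.

\begin{prop}[No sudden appearance of mass]\label{rigid}
Let $u_n$ be smooth non-negative functions on $\overline{Q_2}$, which are
translates and rescalings of global subsolutions, and let
$\Sigma_n=\Sigma[u_n]$. Suppose that:
\begin{itemize}
\item[\rm(i)] $\int_{Q_2}u_n\to0$;
\item[\rm(ii)] $\int_{Q_2}\MM_1[u_n]\to0$;
\item[\rm(iii)] $\tr\Sigma_n$ is bounded in $L^1(Q_2)$ and converges weakly-$*$
to a measure $\EE$ such that $\EE(Q_s(z))\le As^3$ whenever
$Q_s(z)\subset Q_2$.
\end{itemize}
Then $\sup_{t\in I_1}\int_{B_1}u_n(t)\to0$.
\end{prop}

\pf We pass to subsequences freely. Fix $\chi\in C_c^\infty(B_{3/2})$ with
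$0\le\chi\le1$ and $\chi=1$ on $B_1$, and let $F_n(t)=\int\chi u_n(t)$. If the
conclusion fails, there are $\eps>0$ and $t_n\in I_1$ with $F_n(t_n)\ge2\eps$
and $t_n\to t_*$.

\smallskip
\emph{Step 1: The stress during the event.} By (i) there are $t_n'<t_n$ with
$t_n-t_n'\to0$ and $\int_{B_2}u_n(t_n')\to0$. The measures
$\omega_n=\int_{t_n'}^{t_n}\tr\Sigma_n\dd t$ on $B_2$ converge weakly-$*$ to a
measure $\omega$, which is dominated by the restriction of $\EE$ to
$\{t_*\}\times B_2$. By (iii), $\omega(B_s(x))\le As^3$ for all small balls in
$B_2$. In particular \emph{$\omega$ is absolutely continuous}. By \eqref{glob}
and (i), for each non-negative $\psi\in C_c^\infty(B_2)$,
\begin{equation}\label{star}
\int\psi u_n(t)+\int_{t_n'}^t\!\int\psi k_n\le o(1)+\int|D^2\psi|\dd\omega_n\,,
\qquad\text{uniformly in } t\in[t_n',t_n]\,.
\end{equation}

Let $s_n\in(t_n',t_n)$ be the last time at which $F_n=\eps$, and let
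$J_n=[s_n,t_n]$. The measures $\omega_n'=\int_{J_n}\tr\Sigma_n\dd t$ converge to
some $\omega'\le\omega$. Since
\[
\eps\le F_n(t_n)-F_n(s_n)\le o(1)+\int|D^2\chi|\dd\omega_n'\,,
\]
we have $\omega'\ne0$. We shall show that $\omega'$ is carried by a Lebesgue
null set, which is a contradiction.

\smallskip
\emph{Step 2: The curve of moments.} For $t\in J_n$ let
\[
\mathbf m_n(t)=\int\chi(y)\,u_n(t,y)\,(1,\,y,\,y\otimes y)\dd y\,.
\]
By \eqref{glob}, and \eqref{star} with $\psi=\chi$, these curves are uniformly
bounded and have uniformly bounded length. After reparametrization at constant
speed on $[0,1]$, they converge uniformly to a Lipschitz curve $\mathbf m$.

A moment vector with positive first entry determines a mass $F$, a barycenter
$p$, and a matrix $V$ of second moments about $p$. Along $\mathbf m$ we have
$F\ge\eps$, so $p(\sigma)$ and $V(\sigma)\ge0$ are Lipschitz in
$\sigma\in[0,1]$.

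We claim that $V(\sigma)\ne0$ for every $\sigma$. Otherwise there are
$\tau_n\in J_n$ such that $\chi u_n(\tau_n)$ converges to a point mass of size
at least $\eps$, located at $p(\sigma)\in\overline{B_{3/2}}$. Applying
\eqref{star} to a cut-off on the ball $B_s(p(\sigma))$ gives
$\eps\le Cs^{-2}\omega(B_s(p(\sigma)))\le CAs$ for all small $s$, which is
absurd.

\smallskip
\emph{Step 3: The stress lies on a ruled surface.} Given a moment vector and a
point $x$, the matrix of second moments about $x$ is
\[
Z=V+F\,(p-x)\otimes(p-x)\,.
\]
Let $\lambda(\mathbf m,x)\ge0$ be the sum of the two smallest eigenvalues of
$Z$. It is a continuous function, and it is the smallest eigenvalue of
$(\tr Z)\,{\rm Id}-Z$. For the vector $\mathbf m_n(t)$, this last matrix is
$\int\chi(y)u_n(t,y)\Pi(x-y)\dd y$. Since $|x-y|<4$ for $x\in B_2$ and
$y\in\supp\chi$,
\[
\MM_1[u_n](t,x)\ge\lambda(\mathbf m_n(t),x)\,\tr\Sigma_n(t,x)
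\qquad\text{on } J_n\times B_2\,.
\]
By (ii) and the uniform convergence of the curves, the continuous function
$\lambda_*(x)=\min_\sigma\lambda(\mathbf m(\sigma),x)$ vanishes $\omega'$-almost
everywhere.

If $\lambda(\mathbf m(\sigma),x)=0$, then $Z$ has rank at most one. As
$V(\sigma)\ne0$, the matrix $V(\sigma)$ has rank one and $x-p(\sigma)$ belongs
to its range. Thus $\{\lambda_*=0\}$ is contained in the union of the images of
the three locally Lipschitz maps
\[
[0,1]\times\R\ni(\sigma,\tau)\mapsto p(\sigma)+\tau V(\sigma)e_i\,,\qquad i=1,2,3\,.
\]
This is a null set in $\R^3$. \eop

\section{Proof of the main results}

By \eqref{scal}, we may assume in Theorems~\ref{main} and \ref{large} that
$M=1$.

\subsection{Approximate solutions}

Choose densities $\rho_{0,n}\in C_c^\infty(\R^3)$ of mass at most $1$ that
converge to $\rho_0$ in $L^1$, and also in $L^1(|x|^2\dd x)$ if $\rho_0$ has a
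finite second moment. Let $\rho_n$ solve
\[
\partial_t\rho_n=\Delta\rho_n-\dv(\rho_n\nabla c_n)-\frac1n\rho_n^3\,,\qquad
c_n=G*\rho_n\,,\qquad\rho_n(0)=\rho_{0,n}\,.
\]
The maximum principle gives $0\le\rho_n\le\max\{n,\|\rho_{0,n}\|_\infty\}$. So
the local solution exists for all time, and by linear parabolic theory
\cite{LSU} it is a global subsolution. Testing \eqref{glob} against a function
that vanishes on $B_R$ and equals $1$ outside $B_{2R}$, and using
Theorem~\ref{energy}, we find
\begin{equation}\label{tight}
\int_{|x|>2R}\rho_n(t)\le\int_{|x|>R}\rho_{0,n}+CR^{-2}(1+t)\,.
\end{equation}

By Theorem~\ref{energy} and Lemma~\ref{mora}, we may pass to a subsequence along
which
\[
|\nabla c_n|^2\rightharpoonup\EE_1\,,\qquad
\tr\Sigma[\rho_n]\rightharpoonup\EE_2\,,\qquad
\MM_r[\rho_n]\rightharpoonup\overline\MM_r\quad(r=2^{-j},\ j\ge2)
\]
as Radon measures on $(0,\infty)\times\R^3$. Let $\EE=\EE_1+\EE_2$. Both $\EE$
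and $\sum_r\overline\MM_r$ are finite on $(0,T)\times\R^3$ for each $T$.

\emph{We define $S$ to be the set of points that have no neighborhood on which
the sequence $\rho_n$ is uniformly bounded.} It is relatively closed. By
Corollary~\ref{smallen},
\begin{equation}\label{lower}
\EE_1\big(\overline{Q_r(z)}\big)\ge\eps_0r^3\qquad
\text{if } z\in S \text{ and } \overline{Q_r(z)}\subset\{t>0\}\,.
\end{equation}
If a subsequence of $\rho_n$ is bounded near $z$, then so is $\nabla c_n$, since
the mass is bounded. Then $\EE_1$ has a bounded density near $z$, and
\eqref{lower} fails for small $r$. Hence
\begin{equation}\label{subseq}
\text{no subsequence of $\rho_n$ is uniformly bounded near a point of $S$.}
\end{equation}

We shall use a standard consequence of Vitali's covering lemma and outer
regularity. If $\mu$ is a Radon measure and $E$ is a Borel set, then
\begin{equation}\label{dens}
\limsup_{r\to0}r^{-3}\mu(Q_r(z))\ge\lambda\ \text{ for all } z\in E
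\qquad\Longrightarrow\qquad\lambda\,\PP^3(E)\le C\mu(E)\,.
\end{equation}
By \eqref{lower}, $\PP^3(E)\le C\EE(E)$ for Borel sets $E\subset S$. In
particular $S$ has zero Lebesgue measure.

Outside $S$, $\rho_n$ and $\nabla c_n$ are locally bounded. Near any such point,
$c_n$ is the potential of the local part of $\rho_n$ plus a harmonic function,
all of whose spatial derivatives are bounded in terms of the mass. Interior
parabolic estimates \cite{LSU} and a bootstrap then bound all spatial
derivatives of $\rho_n$ locally, and the equation bounds their time derivatives.
So a further subsequence converges, with all spatial derivatives, locally
uniformly outside $S$. Call the limit $\rho$, and put $\rho=0$ on $S$ and
$\rho(0)=\rho_0$.

The entropy bound in Theorem~\ref{energy} and \eqref{tight} show that
$\rho_n\to\rho$ in $L^1((0,T)\times\R^3)$ for each $T$. Hence
$\nabla c_n\to\nabla G*\rho$ in $L^1_{\rm loc}$. This proves (1.2.2). Lower
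semicontinuity gives (1.2.3), and with it (1.1.2).

\subsection{The size of the singular set}

\begin{prop}[The singular set is null]\label{null}
$\PP^3(S)=0$.
\end{prop}

\pf For an integer $A\ge1$, let $S_A$ be the closed set of $z=(t,x)\in S$ such
that $1/A\le t\le A$ and $\EE(Q_r(z))\le Ar^3$ for all $r<1/A$. By \eqref{dens},
the upper density of $\EE$ is finite $\PP^3$-almost everywhere. So it suffices
to show that each $S_A$ is null. For any point $z'$ and any $s<1/(2A)$,
\begin{equation}\label{upper}
\EE\big(S_A\cap Q_s(z')\big)\le8As^3\,,\qquad\text{and so}\qquad
\PP^3\big(S_A\cap Q_s(z')\big)\le CAs^3\,.
\end{equation}

We claim that at $\PP^3$-almost every $z\in S_A$, as $r\to0$ through dyadic
values,
\begin{equation}\label{typ}
r^{-3}\int_{Q_{3r}(z)}\rho\to0\,,\qquad
r^{-3}\,\EE\big(Q_{3r}(z)\setminus S_A\big)\to0\,,\qquad
r^{-3}\,\overline\MM_r\big(Q_{3r}(z)\big)\to0\,.
\end{equation}
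The first two limits follow from \eqref{dens}, applied to measures that vanish
on $S_A$. For the third, Fubini's theorem and \eqref{upper} give
\[
\int_{S_A}\sum_{r<1/(6A)}r^{-3}\,\overline\MM_r\big(Q_{3r}(z)\big)\dd\PP^3(z)
\le CA\sum_r\overline\MM_r\big((0,A+1)\times\R^3\big)<\infty\,.
\]

It remains to show that no $z=(t_0,x_0)\in S_A$ satisfies \eqref{typ}. Suppose
that one does. For each small $r$ we have
$\int_{Q_r(z)}|\nabla c_n|^2\le9Ar^3$ for all large $n$. By
Theorem~\ref{epsreg} and \eqref{subseq},
\begin{equation}\label{big}
\sup_{|t-t_0|<r^2}\frac1r\int_{B_r(x_0)}\rho_n(t)>\eps_{9A}
\qquad\text{for all large } n\,.
\end{equation}
Let $\EE^r$ be $r^{-3}$ times the image of $\EE$ under the parabolic dilation
that takes $Q_{3r}(z)$ to $Q_3$. These measures are bounded on $Q_3$, so they
converge along a sequence of dyadic radii $r_i\to0$. By the second limit in
\eqref{typ}, only the part of $\EE$ on $S_A$ survives. So by \eqref{upper}, the
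limit $\EE^0$ satisfies $\EE^0(Q_s(z'))\le8As^3$ for all $Q_s(z')\subset Q_3$.

Now let
\[
u_i(t,x)=r_i^2\,\rho_{n_i}(t_0+r_i^2t,\,x_0+r_ix)\,,
\]
with $n_i$ tending to infinity sufficiently fast. The first and third limits in
\eqref{typ} give hypotheses (i) and (ii) of Proposition~\ref{rigid}. Along a
subsequence, $\tr\Sigma[u_i]$ is bounded in $L^1(Q_2)$ and converges to a
measure dominated by $\EE^0$, which gives (iii). We conclude that
$\sup_{t\in I_1}\int_{B_1}u_i(t)\to0$. For $n_i$ large, this contradicts
\eqref{big}. \eop

\subsection{Verification that $\rho$ is a dissipative renormalized solution}

\pfof{Theorem~\ref{main}} Cover $S$ by cylinders with $\sum r_j^3$ arbitrarily
small. The sum of the radii of the cylinders that meet a given time slice has
integral $2\sum r_j^3$ in $t$. This shows that almost every $S_t$ has zero
length, and completes (1.2.1). The same covering shows that
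\begin{equation}\label{proj}
\text{the projection of $S$ on $\R^3$ has zero Lebesgue measure.}
\end{equation}
Hence $\rho_n(t)\to\rho(t)$ almost everywhere for \emph{every} $t>0$. After a
last extraction, the convergence holds in $L^1$ for almost every $t$. Since the
mass of $\rho_n$ decreases, Fatou's lemma gives $\int\rho(t)\le1$ and (1.2.4).

\smallskip
\emph{The renormalized equation.} By the chain rule, \eqref{ren} holds outside
$S$. Let $\psi$ be a test function and $\delta>0$. Cover the compact set
$S\cap\supp\psi$ by finitely many cylinders $Q_{r_j}(z_j)$ with $r_j\le1$ and
$\sum r_j^3<\delta$. Let $\eta$ be the maximum of standard cut-offs that equal
$1$ on $Q_{r_j}(z_j)$ and are supported in $Q_{2r_j}(z_j)$. Then
\[
\iint\big(\eta+|\partial_t\eta|+|\nabla\eta|^2\big)\le C\delta\,.
\]
Test \eqref{ren} against $\psi(1-\eta)$, integrating the Laplacian by parts
once. The function $\beta(\rho)$ is bounded. By (1.1.2), its gradient is in
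$L^2$ and the last three terms of \eqref{ren} are locally integrable. So all
terms containing $\eta$ vanish as $\delta\to0$, and (1.1.3) follows.

\smallskip
\emph{The initial data.} Fix $\lambda>0$ and let $v_n=\min\{\rho_n,\lambda\}$.
By concavity of the truncation,
\[
\partial_tv_n\ge\Delta v_n-\dv(v_n\nabla c_n)-\lambda\rho_n-\lambda^3/n\,.
\]
On each ball, $\nabla c_n(t)$ is bounded in $L^1$ uniformly in $n$ and $t$. Thus
for non-negative $\psi\in C_c^\infty(\R^3)$ we get, in the limit,
\[
\int\psi\min\{\rho(t),\lambda\}\ge\int\psi\min\{\rho_0,\lambda\}-C_{\psi,\lambda}\,t\,.
\]
Let $E\subset\{\rho_0\ge\lambda\}$ be measurable. Approximating $1_E$ by such
$\psi$ in $L^1$, we find that $\int_E(\lambda-\rho(t))_+\to0$ as $t\to0$.
Approximating $\rho_0$ from below by simple functions, we deduce that
$\int(\rho_0-\rho(t))_+\to0$. Since $\int\rho(t)\le\int\rho_0$, the distance
$\|\rho(t)-\rho_0\|_1$ is at most twice this integral. This proves (1.1.1). \eop

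\subsection{Large time asymptotics}

\pfof{Theorem~\ref{large}} Let $t\ge1$ and $r=\sqrt t/2$. By
Theorem~\ref{energy}, $r^{-3}\int_{Q_r(t,x)}|\nabla c_n|^2\le Ct^{-1/2}$ for
every $x$. By Corollary~\ref{smallen}, there is an absolute constant $T_0$ such
that $\|\rho_n(t)\|_\infty\le C/t$ for $t\ge T_0$. Then
$\|\nabla c_n\|_\infty\le C\|\rho_n\|_\infty^{2/3}\le Ct^{-2/3}$, and Duhamel's
formula on $[t/2,t]$ gives, for $t\ge2T_0$,
\[
\|\rho_n(t)\|_\infty\le Ct^{-3/2}+Ct^{-1/6}\sup_{t/2\le s\le t}\|\rho_n(s)\|_\infty\,.
\]
Using this three times, we get $\|\rho_n(t)\|_\infty\le Ct^{-3/2}$ for
$t\ge C_*:=8T_0$. For such $t$ the slice $S_t$ is empty, $\rho_n(t)\to\rho(t)$
in $L^1$ by \eqref{tight}, and the damping term tends to zero in $L^1$. So the
mass of $\rho(t)$ is a constant $M_\infty$. Moreover
$\|\nabla c(t)\|_\infty\le C/t$, whence
\[
\|\rho(t)-\Gamma_{t-C_*}*\rho(C_*)\|_1\le C\int_{C_*}^t(t-s)^{-1/2}s^{-1}\dd s\to0
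\qquad\text{as } t\to\infty\,.
\]
This gives the convergence to $M_\infty\Gamma_t$.

To see that $M_\infty>0$, use (1.1.1) and \eqref{proj} to find $t_0\in(0,C_*)$
and $x_0$ such that $\rho(t_0,x_0)>0$ and the segment $[t_0,C_*]\times\{x_0\}$
misses $S$. In a tube around this segment, $\rho$ is a non-negative
supersolution of a linear parabolic equation with bounded drift. By the strong
maximum principle, $\rho(C_*,x_0)>0$.

Finally, let $M_n(t)$ and $V_n(t)$ be the mass and second moment of $\rho_n(t)$.
By Jensen's inequality, $4\pi\int\rho_nc_n\ge M_n^2(2V_n/M_n)^{-1/2}$. Hence, by
\eqref{glob} and \eqref{stress2},
\[
V_n'\le M_n\Big(6-\frac{M_n^{3/2}}{4\pi\sqrt{2V_n}}\Big)\,.
\]
Suppose that $M_\infty^3>1152\pi^2\int|x|^2\rho_0$. Choose $M'<M_\infty$ and
$V'>\int|x|^2\rho_0$ with $M'^3>1152\pi^2V'$. For any $T\ge C_*$ and all large
$n$, we have $V_n(0)\le V'$ and $M_n\ge M'$ on $[0,T]$. Then $V_n'\le-\kappa$ on
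$[0,T]$, where $\kappa>0$ depends only on $M'$ and $V'$. This is impossible for
$T>V'/\kappa$. \eop

\subsection{Weak-strong uniqueness}

\pfof{Theorem~\ref{ws}} Fix $T<T^*$. On $[0,T]$, the classical solution
$\bar\rho$ is continuous in $L^1$, has mass $M$, and is bounded by some
$\Lambda\ge\|\rho_0\|_\infty$. Its drift $\nabla\bar c$ is bounded, so Duhamel's
formula gives
$\|\nabla\bar\rho(t)\|_1+\|\nabla\bar\rho(t)\|_\infty\le C't^{-1/2}$. Here $C'$
denotes constants depending on $\bar\rho$ and $T$.

Let $\rho$ be a dissipative renormalized solution. Choose a non-decreasing
$\beta$ as in (1.1.3) with $\beta(s)=s$ for $s\le\Lambda$, and let
$z=\bar\rho-\beta(\rho)$. Then $z_+=(\bar\rho-\rho)_+$, and $z(t)\to0$ in $L^1$
as $t\to0$. By \eqref{ren} and (1.1.2), $F:=\partial_tz-\Delta z$ belongs to
$L^1((0,T)\times\R^3)$. Kato's inequality for the heat equation gives, for
almost every $t$,
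\[
\int z_+(t)\le\int_0^t\!\!\int_{\{z>0\}}F\,.
\]
On $\{z>0\}$ we have $\rho<\Lambda$, and so
\[
F=-\nabla z\cdot\nabla c-\nabla\bar\rho\cdot\nabla(\bar c-c)+(\bar\rho+\rho)z\,.
\]
For almost every time, $z_+\in H^1\cap L^\infty$ and $\nabla c\in L^2$, so that
$\int\nabla z_+\cdot\nabla c=\int\rho z_+$. This cancels the term $\rho z$.
Furthermore,
\[
\int|\nabla\bar\rho|\,|\nabla(\bar c-c)|
\le\big\||\nabla G|*|\nabla\bar\rho|\big\|_\infty\|\bar\rho-\rho\|_1
\le C't^{-1/2}\|\bar\rho-\rho\|_1\,.
\]
Since $\int\rho(t)\le\int\bar\rho(t)$, we have
$\|\bar\rho-\rho\|_1\le2\int z_+$. Altogether,
\[
\int z_+(t)\le\int_0^t\big(\Lambda+C's^{-1/2}\big)\int z_+(s)\dd s\,.
\]
By Gronwall's lemma $z_+=0$, and hence $\rho=\bar\rho$, almost everywhere. \eop

\begin{thebibliography}{99}\small

\bibitem{Bi} P. Biler, Existence and nonexistence of solutions for a model of
gravitational interaction of particles, III, \emph{Colloq. Math.} 68 (1995).

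\bibitem{BCC} A. Blanchet, E. A. Carlen, J. A. Carrillo, Functional
inequalities, thick tails and asymptotics for the critical mass
Patlak-Keller-Segel model, \emph{J. Funct. Anal.} 262 (2012).

\bibitem{BDP} A. Blanchet, J. Dolbeault, B. Perthame, Two-dimensional
Keller-Segel model: optimal critical mass and qualitative properties of the
solutions, \emph{Electron. J. Differential Equations} 2006, No. 44.

\bibitem{BCKSV} M. P. Brenner, P. Constantin, L. P. Kadanoff, A. Schenkel,
S. C. Venkataramani, Diffusion, attraction and collapse, \emph{Nonlinearity} 12
(1999).

\bibitem{BC} F. Buseghin, C. Collot, Determination of the long-time dynamics for
the 2D Keller-Segel equation at critical mass, arXiv:2606.20866.

\bibitem{CC} L. Caffarelli, X. Cabr\'e, \emph{Fully Nonlinear Elliptic
Equations}, Amer. Math. Soc., 1995.

\bibitem{CKN} L. Caffarelli, R. Kohn, L. Nirenberg, Partial regularity of
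suitable weak solutions of the Navier-Stokes equations, \emph{Comm. Pure Appl.
Math.} 35 (1982).

\bibitem{CLW} H. Chen, J.-M. Li, K. Wang, Blow up analysis for Keller-Segel
system, arXiv:2210.12299.

\bibitem{CS} Y. Chen, M. Struwe, Existence and partial regularity results for
the heat flow for harmonic maps, \emph{Math. Z.} 201 (1989).

\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao,
Global existence and scattering for rough solutions of a nonlinear Schr\"odinger
equation on $\R^3$, \emph{Comm. Pure Appl. Math.} 57 (2004).

\bibitem{CGMN} C. Collot, T.-E. Ghoul, N. Masmoudi, V. T. Nguyen,
Collapsing-ring blowup solutions for the Keller-Segel system in three dimensions
and higher, \emph{J. Funct. Anal.} 285 (2023).

\bibitem{CPZ} L. Corrias, B. Perthame, H. Zaag, Global solutions of some
chemotaxis and angiogenesis systems in high space dimensions, \emph{Milan J.
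Math.} 72 (2004).

\bibitem{DL} R. J. DiPerna, P.-L. Lions, On the Cauchy problem for Boltzmann
equations: global existence and weak stability, \emph{Ann. of Math.} 130 (1989).

\bibitem{DS} J. Dolbeault, C. Schmeiser, The two-dimensional Keller-Segel model
after blow-up, \emph{Discrete Contin. Dyn. Syst.} 25 (2009).

\bibitem{Fl} G. Fl\"uchter, Formation and behavior of Dirac singularities in the
parabolic-elliptic Keller-Segel system in dimensions $n\ge3$, arXiv:2605.00110.

\bibitem{HNS} T. Y. Hou, V. T. Nguyen, P. Song, Axisymmetric type II blowup
solutions to the three-dimensional Keller-Segel system, arXiv:2502.19775.

\bibitem{IK} J. H. Irving, J. G. Kirkwood, The statistical mechanical theory of
transport processes. IV, \emph{J. Chem. Phys.} 18 (1950).

\bibitem{KS} E. F. Keller, L. A. Segel, Initiation of slime mold aggregation
viewed as an instability, \emph{J. Theoret. Biol.} 26 (1970).

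\bibitem{LSU} O. A. Ladyzhenskaya, V. A. Solonnikov, N. N. Ural'tseva,
\emph{Linear and Quasi-linear Equations of Parabolic Type}, Amer. Math. Soc.,
1968.

\bibitem{Le} J. Leray, Sur le mouvement d'un liquide visqueux emplissant
l'espace, \emph{Acta Math.} 63 (1934).

\bibitem{LSV} S. Luckhaus, Y. Sugiyama, J. J. L. Vel\'azquez, Measure valued
solutions of the 2D Keller-Segel system, \emph{Arch. Ration. Mech. Anal.} 206
(2012).

\bibitem{Pa} C. S. Patlak, Random walk with persistence and external bias,
\emph{Bull. Math. Biophys.} 15 (1953).

\bibitem{Ve} J. J. L. Vel\'azquez, Point dynamics in a singular limit of the
Keller-Segel model, I and II, \emph{SIAM J. Appl. Math.} 64 (2004).

\bibitem{Wi1} M. Winkler, Large-data global generalized solutions in a
chemotaxis system with tensor-valued sensitivities, \emph{SIAM J. Math. Anal.}
47 (2015).

\bibitem{Wi2} M. Winkler, $L^1$ solutions to parabolic Keller-Segel systems
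involving arbitrary superlinear degradation, \emph{Ann. Sc. Norm. Super. Pisa
Cl. Sci.} (5) 24 (2023).

\bibitem{Zh} A. Zhigun, Generalised global supersolutions with mass control for
systems with taxis, arXiv:1806.06715.

\end{thebibliography}
\end{document}
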